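\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\sgn}{sgn}

\title[Poisson statistics]{Poisson statistics for perturbations of the harmonic oscillator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Berry--Tabor conjecture for weak perturbations of periodic Hamiltonians with two degrees of freedom, when the number of overlapping eigenvalue clusters tends to infinity more slowly than any power of the frequency. Under a nondegeneracy condition on the averaged perturbation, the rescaled spectrum converges to a Poisson process and the level spacings are exponential, apart from doublets forced by time reversal. There is no averaging over operators or over Planck's constant. The result applies to the whole spectrum of explicit perturbations of the planar harmonic oscillator. It also applies, just above the overlap threshold, to almost every potential well in $1:1$ resonance and to the H\'enon--Heiles well.
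\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Write $H_0=\frac12(\Delta+|x|^2)$ for the harmonic oscillator on $\RR^2$, where $\Delta\ge0$, and $p_2=\frac12(|x|^2+|\xi|^2)$ for its symbol. Each integer $k\geq1$ is an eigenvalue of multiplicity $k$, and a perturbation spreads it into a cluster. Doll, Gannot and Wunsch \cite{DGW} showed that a perturbation of order one with nondegenerate average makes the clusters overlap so thoroughly that the Weyl remainder becomes $o(\lambda)$. The spectrum is then evenly distributed on intervals of length one, each of which holds about $\lambda$ eigenvalues.

This paper concerns the scale $1/\lambda$ of individual eigenvalues. The averaged system is integrable, so the conjecture of Berry and Tabor \cite{BT} predicts that at this scale the eigenvalues look like independent random points. We prove this when the overlap grows slowly.

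For $0\le\beta\le1$, let $\Pi_\beta$ be the union of two independent Poisson processes on $\RR$, of intensities $1-\beta$ and $\beta/2$, with the points of the second counted twice. Thus $\Pi_0$ is the standard Poisson process. Let $x_1\le x_2\le\cdots$ be a sequence, possibly depending on $n$, with $x_1=o(n)$ and $x_n\sim n$. We say that its first $n$ terms \emph{have statistics $\Pi_\beta$} if, for $X$ uniform in $[0,n]$, the point process $\sum_j\delta_{x_j-X}$ converges in law to $\Pi_\beta$ as $n\to\infty$. This implies (see \S\ref{sec:unfold}) the spacing law
\begin{equation}\label{eq:gaps}
\frac1n\#\{j<n: x_{j+1}-x_j>r\}\longrightarrow(1-\tfrac\beta2)\,e^{-(1-\beta/2)r},\qquad r>0 .
\end{equation}

We begin with the classical hypotheses. Let $M$ be $\RR^2$ or a closed surface, and let $J$ be a compact interval. Let $p$ be a function on $T^*M$ such that $p^{-1}(J)$ is compact, and such that $p$ is smooth and $dp\ne0$ near this set. Let $(2\pi)^2\rho(E)$ be the Liouville volume of $\{p=E\}$. Let $\Omega\subset T^*M$ be an invariant open set in which every orbit of $p$ has least period $2\pi$. For real $q\in C^\infty(\Omega)$ put
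\[
f=\langle q\rangle=\frac1{2\pi}\int_0^{2\pi}q\circ\exp(tH_p)\,dt .
\]
A \emph{regular torus} is a compact component of a level set $\{p=y,\ f=s\}\subset\Omega$ on which $dp\wedge df\neq0$. We always assume that regular tori fill $p^{-1}(J)$ up to a null set.

The regular tori form a surface with local coordinates $(y,s)$. Near each of them there are action variables $I_1=p$ and $I_2=G(p,f)$ with $\pa_sG>0$. The function
\[
T(y,s)=2\pi\,\pa_sG(y,s)
\]
is the period of the flow of $f$ on the space of orbits of $p$. The following conditions refer to tori with energy in $J$.

\begin{enumerate}[(A)]\itemsep4pt
\item Let $\Lambda_1,\dots,\Lambda_k$ be regular tori with the same energy $y$ and distinct values $s_1,\dots,s_k$ of $f$, and let $T_i$ be the period function near $\Lambda_i$. For nonzero polynomials $Q_1,\dots,Q_k$, the function
\begin{equation}\label{eq:A}
\sigma\longmapsto\sum_{i=1}^k\big(Q_i(\pa_s)T_i\big)(y,s_i+\sigma)
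\end{equation}
does not vanish to infinite order at $\sigma=0$.
\item For almost every regular torus, with action $G$, the action $\widetilde G$ of any other regular torus with the same $(y,s)$ satisfies $d\widetilde G\notin\QQ\,dy+\QQ\,dG$.
\end{enumerate}

Condition (A) excludes linear differential-difference equations for the period, even formal ones. Condition (B) is empty when the level sets are connected. Suppose that $\Omega,p,q$ are invariant under time reversal $(x,\xi)\mapsto(x,-\xi)$. We then write (B$'$) for the version of (B) in which the mirror image of the torus is exempt, and $\beta(E)$ for the proportion of $\{p=E\}$ filled by tori that differ from their mirror images.

Now let $h\to0$ along any sequence, and let
\begin{equation}\label{eq:W}
\ep=hW,\qquad W\to\infty,\qquad \log W=o(\log(1/h)).
\end{equation}
The number of clusters overlapping at a given energy will be of order $W$. Let $P=P_h$ be self-adjoint on $L^2(M)$ and bounded below, with discrete spectrum $E_1\le E_2\le\cdots$ below $1+\max J$. We assume:
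\begin{enumerate}[(P1)]\itemsep4pt
\item Microlocally in $\Omega$, $P$ is an $h$-pseudodifferential operator with full symbol $p+\ep q_h$, where $q_h\to q$ in $C^\infty(\Omega)$.
\item $\#\{j:E_j\in J\}\sim h^{-2}\int_J\rho(E)\,dE$.
\end{enumerate}
Since $h=o(\ep)$, terms of order $h$ in the symbol do not affect (P1).

\begin{theorem}\label{thm:main}
Assume \eqref{eq:W}, \textup{(P1)}, \textup{(P2)}, \textup{(A)} and \textup{(B)}. Let $E$ be uniformly distributed in $J$. Then, jointly with $E$, the point process
\[
\sum_j\delta_{(E_j-E)/h^2}
\]
converges in law to a Poisson process of intensity $\rho(E)$.

If $P$ commutes with complex conjugation and \textup{(B$'$)} replaces \textup{(B)}, the limit is $\Pi_{\beta(E)}$, rescaled to have intensity $\rho(E)$.
\end{theorem}

The first application is to the entire spectrum of a fixed operator. As in \cite{DGW}, let $\Gamma^0$ denote the isotropic symbols of order zero, defined by $|\pa^\alpha a|\le C_\alpha\langle(x,\xi)\rangle^{-|\alpha|}$.

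\begin{theorem}\label{thm:fixed}
Let $a\in\Gamma^0$ be real and classical, and suppose that \textup{(A)} and \textup{(B)} hold when $p=p_2$ and $q$ is the principal part $a_0$ of $a$. This is the case for $a_0=(x_1^4+x_1^2x_2^2)/p_2^2$. Let $\lambda_j$ be the eigenvalues of either of the following operators:
\begin{enumerate}[\upshape(i)]\itemsep3pt
\item $H_0+\Op_W(a\log(1+p_2)+b)$, for any real $b\in\Gamma^0$;
\item $\frac12(-i\nabla-\mathbf A)^2+\frac12|x|^2+V(x)$, where
\[
\mathbf A(x)=\frac{\log^2\langle x\rangle}{|x|^2}\,(-x_2,x_1),
\]
for any real $V$ with $|\pa^\alpha V|\le C_\alpha\langle x\rangle^{-|\alpha|}$.
\end{enumerate}
Then $x_j=\lambda_j^2/2$ has statistics $\Pi_0$.

For the operator $H_0+\Op_W((1+p_2)^{m/2}a)$, whose perturbation has order $m>0$, and for every $r>0$, we have
\begin{equation}\label{eq:smallorder}
\lim_{m\to0^+}\limsup_{n\to\infty}\Big|\frac1n\#\{j<n:x_{j+1}-x_j>r\}-e^{-r}\Big|=0 .
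\end{equation}
\end{theorem}

The regime \eqref{eq:W} also occurs at the bottom of any well in $1:1$ resonance. Let $V\in C^\infty(\RR^2)$ be positive away from $0$, with $\liminf_{|x|\to\infty}V>0$ and
\[
V=\tfrac12|x|^2+V_3+V_4+O(|x|^5),
\]
where $V_j$ is a form of degree $j$. Let $g$ be the cubic form in $(x,\xi)$ with $H_{p_2}g=V_3$, and put $q=V_4+\frac12H_gV_3$. Then $f=\langle q\rangle$ is the quartic Birkhoff normal form. The invariants
\[
S_1=x_1x_2+\xi_1\xi_2,\quad S_2=x_1\xi_2-x_2\xi_1,\quad S_3=\tfrac12(x_1^2+\xi_1^2-x_2^2-\xi_2^2)
\]
identify the orbits of energy one with the unit sphere. The function $f$ is a quadratic form in $p_2,S_1,S_2,S_3$, and it is even in $S_2$ by time reversal. Hence $f=F(S_1,S_3)$ on the sphere, with $F$ a polynomial of degree at most two. Let $\beta$ be the proportion of the sphere covered by level curves that do not meet $\{S_2=0\}$.

\begin{theorem}\label{thm:well}
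Suppose that the quadratic part of $F$ is nondegenerate and that \textup{(B$'$)} holds. Let $\lambda_j$ be the eigenvalues of $\frac12\hbar^2\Delta+V$. If
\[
\hbar\to0,\qquad n\hbar\to\infty,\qquad n=\hbar^{-1-o(1)},
\]
then the first $n$ of the numbers $\lambda_j^2/(2\hbar^2)$ have statistics $\Pi_\beta$.

Condition \textup{(B$'$)} holds whenever the level sets of $F$ in the closed unit disc are connected. For every $V_3$, both hypotheses hold for Lebesgue almost every $V_4$.
\end{theorem}

The terms of $V$ beyond fourth order play no role, and the exceptional $V_4$ are described in Lemma \ref{lem:B}. Here are two examples.
\begin{itemize}\itemsep3pt
\item For $V=\frac12|x|^2+x_1^4+x_1^2x_2^2$, the spacings have density $e^{-r}$.
\item For the confined H\'enon--Heiles potential $\frac12|x|^2+x_1^2x_2-\frac13x_2^3+|x|^6$, the spacing distribution is $\frac12\delta_0+\frac14e^{-r/2}dr$.
\end{itemize}
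There is a similar statement for Laplacians.

\begin{corollary}\label{cor:sphere}
On the round sphere $(\mathbb S^2,g_0)$, let $u$ be the sum of a nonconstant quadratic form and any smooth odd function. If $\ep\to0$, $n\ep^2\to\infty$ and $n=\ep^{-2-o(1)}$, then the first $n$ Laplace eigenvalues of $e^{-2\ep u}g_0$ have statistics $\Pi_1$.
\end{corollary}

Our proof needs the upper bound on $W$ in \eqref{eq:W}. For perturbations of a fixed positive order we obtain only \eqref{eq:smallorder}, and we do not prove the Poisson law for the order one operators of \cite{DGW}.

\subsection{Strategy of proof}
A normal form shows that nearly all eigenvalues lie on ladders. Each ladder belongs to one cluster and is locally an arithmetic progression. About $W$ ladders pass a given energy, and each meets a window of length $h^2$ with probability of order $1/W$. We must show that any fixed number of these events are asymptotically independent.

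As the energy moves through an interval of length $h$, the phases of $k$ ladders trace a curve in the $k$-torus. Condition (A) and a divided difference argument show that this curve is nondegenerate, with a loss of a power of $W$. Van der Corput's lemma gains a power of $h$, which outweighs the loss. The argument is stable under perturbations of the phases that are merely $o(1)$ in relative size, so the lower order terms of the normal form are never needed.

One case escapes this argument: two different tori on nearly the same level of $f$ may have proportional period functions. This does happen for potential wells. A lattice count based on (B) shows that such pairs are negligible.

\subsection{Prior results}
Sinai \cite{Sin} and Major \cite{Maj} proved Poisson laws for lattice points near random curves of low regularity. For actual Hamiltonians most results concern pair correlation. Sarnak \cite{Sar} treated almost every flat torus, and Eskin--Margulis--Mozes \cite{EMM} and Marklof \cite{Mar} gave Diophantine criteria. Recent examples are the three-dimensional boxes of Kim--Marklof--Welsh \cite{KMW} and the Sutherland model studied by Lutsko \cite{Lut}. Pair correlation does not determine the spacing distribution, and \cite{KMW} points out the lack of a complete proof of the conjecture in even one example.

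The closest results to ours concern sequences modulo one. Marklof and Str\"ombergsson \cite{MS} described the gaps of $\log n$ by superposing independently shifted arithmetic progressions, and that is the mechanism used here. Lutsko and Technau \cite{LT} proved that all correlations of $\alpha(\log n)^A$, $A>1$, are Poissonian. Their theorem may be read as one about the model spectrum $m+n+\alpha(\log n)^A$. The idea that slow growth gives access to all moments, through Wronskians and van der Corput's lemma, appears there. We replace explicit eigenvalue formulas by a condition on the classical dynamics, and we assume neither separability nor exact integrability.

The averaging method for clusters is due to Weinstein \cite{Wei} and Colin de Verdi\`ere \cite{CdV79}. Uribe and Zelditch \cite{UZ} studied spectral statistics on Zoll surfaces, where the clusters do not overlap. Our normal form is a variant of those of Hitrik--Sj\"ostrand \cite{HS} and Hall--Hitrik--Sj\"ostrand \cite{HHS}. For clusters in resonant wells see Charles--V\~u Ng\d{o}c \cite{CV}.

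\section{Quasimodes}

\subsection{The calculus}
Estimates on symbols are always meant in $C^\infty$. We use the semiclassical calculus \cite{Zw} and two standard facts.
\begin{enumerate}[(I)]\itemsep4pt
\item (Egorov's theorem.) Let $b_\tau$, $0\le\tau\le1$, be real symbols bounded in $C_c^\infty$, with time-one flow $\varphi$. Conjugation by the propagator of $\Op(b_\tau)$ turns a symbol $a$ into $a\circ\varphi+O(h)$, uniformly over bounded families.
\item (Quantization of action-angle variables \cite{CdV77,HS}.) Let $\kappa(\theta,I)$ be action-angle coordinates near a Lagrangian torus in $T^*M$. There are $\vartheta=\vartheta(h)\in[0,1)^2$ and a microlocally unitary Fourier integral operator from $L^2_\vartheta$ to $L^2(M)$ which turns a symbol $a$ into $a\circ\kappa+O(h)$ near the torus. Here $L^2_\vartheta$ has the orthonormal basis $e^{in\cdot\theta}$, $n\in\ZZ^2+\vartheta$.
\end{enumerate}

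\subsection{Normal form}
By a \emph{rectangle} we mean a family of regular tori parametrized by a compact set $R=Y\times S$ in the $(y,s)$ plane, lying in a single chart as in (II).

\begin{proposition}\label{prop:quasi}
For each rectangle $R$ there are numbers $\vartheta_1(h)$ and real functions $\cG=\cG_h$, converging to $G$ in $C^\infty$ on a neighborhood of $R$, with the following property. To every $(y,s)\in R$ satisfying
\begin{equation}\label{eq:BS}
y\in h(\ZZ+\vartheta_1),\qquad \cG(y,s)\in h\ZZ
\end{equation}
corresponds a function $u$ with $\|(P-y-\ep s)u\|=O(h^{10})$. These functions are orthonormal up to $O(h^\infty)$ and are microlocalized on the tori of $R$.
\end{proposition}

\begin{proof}
By (II) and (P1), $P$ is microlocally equivalent to an operator on $L^2_\vartheta$ with real Weyl symbol $I_1+\ep(q\circ\kappa+o(1))$. All identities below hold near the tori of $R$, and symbols are cut off in $I$ further away.

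\smallskip\noindent\textbf{Step 1: Removing $\theta_1$.}
Suppose that the symbol is $I_1+\ep w+\ep^jr$, where $w,r$ are bounded and $w$ is independent of $\theta_1$. Initially $j=1$ and $w=0$. Let $\bar r$ be the mean of $r$ in $\theta_1$, and solve $\pa_{\theta_1}b=r-\bar r$. Conjugate by $\exp(i\ep^j\Op(b)/h)$. By Taylor's formula and (I), the new symbol is
\[
I_1+\ep(w+\ep^{j-1}\bar r)+O(\ep^{j+1}).
\]
Since $\ep\le h^{1/2}$, finitely many steps give $I_1+\ep w(I,\theta_2)+O(h^{10})$. Here $w\to f\circ\kappa$. We write $f$ for this limit, which depends only on $I$ and has $\pa_{I_2}f>0$.

\smallskip\noindent\textbf{Step 2: Removing $\theta_2$.}
From now on all generators are independent of $\theta_1$, so conjugation leaves $\Op(I_1)$ unchanged. Regard $I_1$ as a parameter. The level curves of $w_\tau=f+\tau(w-f)$ are graphs over the $\theta_2$ circle. Let $\mathcal J_\tau$ be the function equal to $\frac1{2\pi}\oint I_2\,d\theta_2$ on each such curve, so that $\mathcal J_0=I_2$.

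The area under $\{\mathcal J_\tau=c\}$ does not depend on $\tau$. Therefore $\pa_\tau\mathcal J_\tau$ has mean zero on the orbits of $\mathcal J_\tau$, which are $2\pi$-periodic. We can thus solve $H_{b_\tau}\mathcal J_\tau=-\pa_\tau\mathcal J_\tau$, with $b_\tau=o(1)$. The time-one flow of $b_\tau$ pulls $\mathcal J_1$ back to $I_2$. By (I), its quantization turns $w$ into $\cF(I)+O(h)$, where $\cF\to f$.

Given a symbol $\cF(I)+h^jr$, let $\bar r$ be the mean of $r$ in $\theta_2$, and solve $(\pa_{I_2}\cF)\pa_{\theta_2}b=r-\bar r$. Conjugation by $\exp(ih^{j-1}\Op(b))$ gives $\cF+h^j\bar r+O(h^{j+1})$. After finitely many steps the full symbol is
\[
I_1+\ep\cF(I)+O(h^{10}),\qquad \cF\to f .
\]
The quasimodes are the images of the functions $e^{in\cdot\theta}$. We take $\cG(y,\cdot)+h\vartheta_2$ to be the inverse function of $\cF(y,\cdot)$. The statement on localization holds because each conjugation moves points by $o(1)$.
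\end{proof}

We call the numbers $y+\ep s$ given by \eqref{eq:BS} the \emph{levels} of $R$. Counting lattice points shows that there are $h^{-2}(\iint_R\pa_sG\,dy\,ds+o(1))$ of them.

\subsection{From levels to eigenvalues}\label{sec:rect}
For fixed $y$, the zeros of $\pa_s(\pa_sT/T)$ are isolated. Indeed, at an accumulation point some $(\pa_s-c)T$ would vanish to infinite order, contrary to (A).

Given $\delta>0$, we can therefore choose finitely many disjoint rectangles $R_\nu=Y_\nu\times S_\nu$, with $Y_\nu$ in the interior of $J$, such that
\begin{equation}\label{eq:twist}
\pa_s(\pa_sT/T)\neq0\quad\text{on each }R_\nu,
\end{equation}
and whose tori fill all but $(2\pi)^2\delta$ of the volume of $p^{-1}(J)$.

Under (B$'$) we modify this choice. The symmetric tori form an open and closed subset of the surface of regular tori, because time reversal preserves $(y,s)$. We choose each $R_\nu$ either to consist of symmetric tori, or to have a mirror image disjoint from all the rectangles. In the second case we count its volume and its levels twice, using the complex conjugate quasimodes.

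\begin{lemma}\label{lem:match}
The levels of the $R_\nu$ can be matched injectively with eigenvalues of $P$, counted with multiplicity, with errors $O(h^9)$. At most $(\delta+o(1))h^{-2}$ eigenvalues in $J$ are left unmatched.
\end{lemma}

\begin{proof}
Let $U$ be the map whose columns are the $O(h^{-2})$ quasimodes, and let $D$ be the diagonal matrix of levels. Then $U^*U=1+O(h^\infty)$ and $\|PU-UD\|=O(h^9)$. Replacing $U$ by $U(U^*U)^{-1/2}$, we may assume that it is an isometry. The operator
\[
UDU^*+(1-UU^*)P(1-UU^*)
\]
differs from $P$ by $O(h^9)$ in norm, and it has all the levels among its eigenvalues. The min-max principle gives the matching. The last assertion follows from (P2), since the symplectic volume is $(2\pi)^2\pa_sG\,dy\,ds$.
\end{proof}

\section{Independence of clusters}\label{sec:indep}

Fix the rectangles $R_\nu$, with their functions $G_\nu,\cG_\nu$ and shifts $\vartheta_{1,\nu}$. In this section each level is counted once. Let $\Xi_\nu$ be the process of points $x$ such that $E+ht+h^2x$ is a level of $R_\nu$. Here $E\in J$ is a parameter, and probabilities refer to $t$, which is uniform in $[0,1]$. Put
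\[
\rho_\nu(E)=\mathbf 1_{Y_\nu}(E)\int_{S_\nu}\pa_sG_\nu(E,s)\,ds .
\]

\begin{proposition}\label{prop:poisson}
Every sequence $h\to0$ has a subsequence along which, for almost every $E$, the $\Xi_\nu$ converge jointly in law to independent Poisson processes of intensities $\rho_\nu(E)$.
\end{proposition}

We discard the energies within $C\ep$ of an endpoint of some $Y_\nu$, a set of measure $o(1)$. All estimates below are uniform in the remaining $E$.

A \emph{ladder} is a pair $\alpha=(\nu,y)$ with $y\in Y_\nu\cap h(\ZZ+\vartheta_{1,\nu})$ and $s_\alpha:=(E-y)/\ep\in S_\nu$. Set
\[
\Phi_\alpha(t)=h^{-1}\cG_\nu(y,s_\alpha+t/W),\qquad \tau_\alpha=\pa_s\cG_\nu(y,s_\alpha).
\]
The points of the ladder are the solutions $x$ of $\Phi_\alpha(t+hx)\in\ZZ$. For bounded $x$,
\begin{equation}\label{eq:linear}
\Phi_\alpha(t+hx)=\Phi_\alpha(t)+\tau_\alpha x/W+O(W^{-2}).
\end{equation}
Since $\Phi_\alpha'\asymp(hW)^{-1}$, a ladder has at most one point in a given bounded interval, and it has one with probability $O(1/W)$. On such an interval, $\Xi_\nu$ differs from the union of its ladders only through $O(1)$ values of $y$, for which $(E-y)/\ep$ is close to an endpoint of $S_\nu$. We may thus redefine $\Xi_\nu$ as the union of its ladders.

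\subsection{Oscillatory integrals}

\begin{lemma}\label{lem:equi}
Fix $k$, $K$ and bounded intervals $B_1,\dots,B_k$. Suppose that the ladders $\alpha_i=(\nu_i,y_i)$ satisfy
\begin{equation}\label{eq:jet}
\max_{1\le l\le K}\Big|\sum_{i=1}^km_i\,\pa_s^l\cG_{\nu_i}(y_i,s_{\alpha_i}+t/W)\Big|\ge W^{-K}|m|
\end{equation}
for all $m\in\ZZ^k$ and $t\in[0,1]$. Then the probability that each $\alpha_i$ has a point in $B_i$ is
\[
W^{-k}\Big(\prod_i\tau_{\alpha_i}|B_i|+o(1)\Big),
\]
uniformly in the ladders.
\end{lemma}

\begin{proof}
For $m\ne0$ put $\phi=\sum m_i\Phi_{\alpha_i}$ and $\Theta=h^{-1}W^{-2K}|m|$. At each $t$, one of $\phi',\dots,\phi^{(K)}$ has modulus at least $\Theta$. All derivatives of orders $1$ to $K+1$ are $O(W^{2K}\Theta)$. So we can divide $[0,1]$ into $O(W^{2K})$ intervals, on each of which some $\phi^{(l)}$ has modulus at least $\Theta/2$ and $\phi'$ has variation $O(\Theta)$.

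On such an interval the integral of $e^{2\pi i\phi}$ is $O(\Theta^{-1/l})$. For $l=1$ this follows by integrating by parts. For $l\ge2$ it is van der Corput's lemma \cite[Chapter VIII, Proposition 2]{St}. By \eqref{eq:W},
\[
\int_0^1e^{2\pi i\phi(t)}\,dt=O(W^{2K+2}h^{1/K})=O(h^{1/(2K)}).
\]

The Erd\H os--Tur\'an--Koksma inequality \cite[Theorem 1.21]{DT} bounds the discrepancy of a probability measure on $\RR^k/\ZZ^k$ by $C_k(N^{-1}+\mu\log^kN)$, for any $N\ge2$, if its nontrivial Fourier coefficients are at most $\mu$. Taking $N\asymp1/h$, we find that $(\Phi_{\alpha_i}(t))_i$ has discrepancy $O(h^{1/(3K)})=o(W^{-k})$. By \eqref{eq:linear}, our event lies between two events that require this vector to belong to a box with sides $\tau_{\alpha_i}|B_i|/W+O(W^{-2})$.
\end{proof}

Call a tuple of distinct ladders \emph{$\eta$-separated} if $|s_\alpha-s_{\alpha'}|\ge\eta$ whenever two of its members $\alpha,\alpha'$ come from different rectangles. Nothing is required of ladders from the same rectangle.

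\begin{lemma}\label{lem:jets}
For each $k$ and $\eta>0$ there is $K$ such that, for small $h$, every $\eta$-separated $k$-tuple satisfies \eqref{eq:jet}.
\end{lemma}

\begin{proof}
Fix the number $k_\nu$ of ladders from each rectangle. Consider the compact set of configurations consisting of an energy $E$, lying in $Y_\nu$ whenever $k_\nu>0$, and of nodes $s_{\nu,1},\dots,s_{\nu,k_\nu}\in S_\nu$. Nodes with different $\nu$ must be at least $\eta$ apart, but nodes with the same $\nu$ may coincide.

Let $D_{\nu,j}$ be the divided difference in $s$ at $s_{\nu,1},\dots,s_{\nu,j}$. It depends continuously on the nodes. For each $\nu$, the $D_{\nu,j}$ form a basis of the span of the derivatives at the distinct nodes, of orders less than their multiplicities. A linear relation among the $k$ sequences
\[
\big(D_{\nu,j}\,\pa_s^lG_\nu(E,\cdot)\big)_{l\ge1}
\]
would therefore make a function \eqref{eq:A} vanish to infinite order. So these sequences are independent by (A). By compactness there are $K,c>0$ such that
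\begin{equation}\label{eq:dd}
\max_{1\le l\le K}\Big|\sum_{\nu,j}m'_{\nu,j}D_{\nu,j}\,\pa_s^lG_\nu(E,\cdot)\Big|\ge c|m'|
\end{equation}
for all configurations and all $m'\in\RR^k$. For small $h$ this remains true, with $c/2$, if $G_\nu(E,\cdot)$ is replaced by $\cG_\nu(E,\cdot+t/W)$.

Now take the $s_{\alpha_i}$ as nodes. Those from one rectangle are at least $1/W$ apart. Newton's formula
\[
\psi(s_{\nu,i})=\sum_{j\le i}(D_{\nu,j}\psi)\prod_{r<j}(s_{\nu,i}-s_{\nu,r})
\]
converts a combination of point values, with coefficients $m$, into a combination of divided differences, with coefficients $m'$. The matrix is triangular, with bounded entries and determinant at least $W^{-k^2}$ in modulus. Hence $|m'|\ge c'W^{-k^2}|m|$.

This gives the lower bound $c''W^{-k^2}|m|$ for the left side of \eqref{eq:jet} with every $y_i$ replaced by $E$. Restoring the $y_i$ costs $O(\ep|m|)$, which is negligible by \eqref{eq:W}. It remains to increase $K$ beyond $k^2$.
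\end{proof}

\subsection{Tori on nearly the same level}
Fix a bounded interval $B$. Let $N_\eta$ be the number of pairs of distinct ladders that are not $\eta$-separated and both have a point in $B$.

\begin{lemma}\label{lem:pairs}
$\displaystyle\lim_{\eta\to0}\limsup_{h\to0}\int\EE N_\eta\,dE=0$.
\end{lemma}

\begin{proof}
Fix $\nu\ne\nu'$, and put $v_\nu=\pa_s^2\cG_\nu/\pa_s\cG_\nu$. By \eqref{eq:twist}, $|\pa_sv_\nu|\ge c>0$ near $R_\nu$. Suppose that $\alpha=(\nu,y)$ and $\alpha'=(\nu',y')$ satisfy
\[
|v_\nu(y,s_\alpha)-v_{\nu'}(y',s_{\alpha'})|\ge C_1/W
\]
with $C_1$ large. Then their two vectors $(\pa_s\cG,\pa_s^2\cG)$ have determinant at least $c/W$ in modulus for all $t$, so \eqref{eq:jet} holds with $K=2$. There are $O(\eta W^2+W)$ pairs that are not separated. By Lemma \ref{lem:equi}, those just considered contribute $O(\eta)+o(1)$.

After integration in $E$, the remaining pairs contribute $O(h^2\mathcal N)$. Here $\mathcal N$ counts the pairs of solutions $(y,s)$, $(y',s')$ of \eqref{eq:BS}, within $O(1/W)$ of $R_\nu$ and $R_{\nu'}$ respectively, such that
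\begin{equation}\label{eq:three}
\begin{gathered}
|y+\ep s-y'-\ep s'|\le Ch^2,\qquad |s-s'|\le2\eta,\\
|v_\nu(y,s)-v_{\nu'}(y',s')|\le C/W.
\end{gathered}
\end{equation}
Label the first solution by the lattice point $n=h^{-1}(y,\cG_\nu(y,s))$, and put $l=(y'-y)/h$, which lies in a fixed translate of $\ZZ$. Then $s'=s-l/W+O(h/W)$. So $(n,l)$ determines the second solution, and
\begin{equation}\label{eq:psi}
\psi_l(n):=h^{-1}\cG_{\nu'}(y+hl,\,s-l/W)\in\ZZ+O(1/W).
\end{equation}

Fix a large integer $L$ and tile the lattice by $L\times L$ squares. In one square $(y,s)$ varies by $O(Lh)$. Since $|\pa_sv_{\nu'}|\ge c$, the last inequality in \eqref{eq:three} leaves $O(1)$ values of $l$ for the whole square. For small $h$ this bound is independent of $L$ and $\eta$. For each such $l$,
\[
\nabla_n\psi_l=(\gamma_1,\gamma_2)+O(\eta)+o(1),\qquad\text{where}\quad dG_{\nu'}=\gamma_1\,dy+\gamma_2\,dG_\nu
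\]
at $(y,s)$. For small $\eta$, this point lies in a fixed compact set on which both actions are defined. The two tori over each point of this set are distinct, and under (B$'$) they are not mirror images.

By (B) or (B$'$), one of $\gamma_1,\gamma_2$ is irrational almost everywhere. Hence there is $d>0$ such that, outside a compact set of measure at most $1/L$, one of the $\gamma_i$ satisfies $\operatorname{dist}(j\gamma_i,\ZZ)>d$ for $1\le j\le L$. The squares meeting this compact set contribute $O(h^{-2}/L)$ to $\mathcal N$.

Take $\eta$ much smaller than $d/L$. In any other square, and for each $l$, \eqref{eq:psi} has at most one solution on each line in the direction of the $i$th axis. Such a square contributes $O(L)$. Altogether $\mathcal N=O(h^{-2}/L)$, and $L$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:poisson}]
Tuples of distinct ladders from one rectangle are always separated. Lemmas \ref{lem:equi} and \ref{lem:jets} therefore bound all moments of each $\Xi_\nu(B)$, and hence of $Z=\sum_\nu\Xi_\nu(B)$.

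Fix labels $\nu_1,\dots,\nu_k$ and intervals $B_i\subset B$. Consider the expected number of $k$-tuples of distinct points whose $i$th member lies in $B_i$ and belongs to $\Xi_{\nu_i}$. The sum of $\tau_\alpha/W$ over the ladders of $R_\nu$ tends to $\rho_\nu(E)$, as a Riemann sum. So the $\eta$-separated tuples contribute
\[
\prod_i\rho_{\nu_i}(E)|B_i|+O(\eta)+o(1).
\]
Since $N_\eta\le Z^2$, the other tuples contribute at most
\[
k^2\,\EE(N_\eta Z^{k-2})\le k^2(\EE N_\eta)^{1/2}(\EE Z^{2k-2})^{1/2}.
\]
By Lemma \ref{lem:pairs}, the mixed factorial moments converge in measure, as functions of $E$, to those of independent Poisson processes. Along a subsequence they converge almost everywhere, for all intervals with rational endpoints. The method of moments completes the proof.
\end{proof}

\section{Period functions}

In this section $F(S_1,S_3)$ is a real quadratic polynomial with nondegenerate quadratic part. We view it as a Hamiltonian on the unit sphere, with a constant multiple of the area form. Each family of regular level curves has a real analytic period function $T(s)$.

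\begin{proposition}\label{prop:periods}
These period functions satisfy \textup{(A)}. Moreover, two regular curves on the same level have commensurable periods.
\end{proposition}

\begin{proof}
\textbf{Step 1: The periods are elliptic.}
Choose complex affine coordinates $u,v$ in the $(S_1,S_3)$ plane such that $F=s_0+uv$. The equations of motion give $\dot u=\kappa S_2u$ with a constant $\kappa\ne0$. Write
\[
\kappa^2(1-S_1^2-S_3^2)=au^2+buv+cv^2+d_1u+d_2v+d_0,\qquad b^2\ne4ac .
\]
On the level $s=s_0+z$, with $z\ne0$, the function $u(t)$ is nonconstant and
\[
\dot u^2=\mathcal Q(u):=au^4+d_1u^3+(d_0+bz)u^2+d_2zu+cz^2 .
\]
The classical invariants of this quartic are polynomials in $z$:
\[
g_2=\Big(ac+\frac{b^2}{12}\Big)z^2+\cdots,\qquad g_3=\Big(\frac{abc}6-\frac{b^3}{216}\Big)z^3+\cdots .
\]
The two displayed coefficients vanish together only if $b=ac=0$, which is excluded. So $g_2$ and $g_3$ are not both constant.

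Let $\wp$ be the Weierstrass function with these invariants, possibly degenerate, and let $\cL(s)$ be its discrete group of periods. With $u_0=u(0)$, a formula of Weierstrass \cite[\S20.6]{WW} reads
\[
\wp(t)=\frac{\dot u(t)\dot u(0)+\mathcal Q(u_0)}{2(u(t)-u_0)^2}+\frac{\mathcal Q'(u_0)}{4(u(t)-u_0)}+\frac{\mathcal Q''(u_0)}{24}.
\]
It extends by continuity to quartics with repeated roots. Thus $T(s)\in\cL(s)\setminus\{0\}$. Real elements of a discrete group are commensurable, which proves the second assertion; the level $s_0$ follows by continuity.

\smallskip\noindent\textbf{Step 2: They have the same singularities.}
We claim that every period function continues along all paths avoiding a finite set $\Sigma\subset\CC$. We also claim that the set $\Sigma_*\subset\Sigma$ of points at which some branch of it is singular is nonempty, and is the same for all period functions.

If $g_2^3-27g_3^2$ vanishes identically, then $g_2$ is nonconstant, and $\cL=\omega\ZZ$ with $\omega^4=4\pi^4/(3g_2)$. Every period function is a constant multiple of a branch of $g_2^{-1/4}$, and the claims follow.

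Otherwise let $\Sigma$ be the zero set of $g_2^3-27g_3^2$. Off $\Sigma$ the groups $\cL(s)$ form a holomorphic family of lattices, and $T$ continues as a section of this family. We show that every local section is a linear combination, with constant coefficients, of branches of $T$. This is clear if the branches generate a group of rank two. If they do not, monodromy preserves up to sign a primitive vector $\omega_1$ proportional to $T$. Complete it to a basis with $\tau=\omega_2/\omega_1$ in the upper half plane. Then $e^{2\pi i\tau}$ is single valued and bounded on $\CC\setminus\Sigma$, hence constant. So every section is a constant multiple of $T$.

It follows that $\Sigma_*$ is the set of points at which some section is singular, and this does not depend on $T$. If $\Sigma_*$ were empty, there would be a basis of entire functions $\omega_1,\omega_2$. Then $\tau$ would again be constant, and so would $g_2\omega_1^4$ and $g_3\omega_1^6$. Each of $g_2,g_3$ would then vanish either identically or nowhere. Both would be constant, contrary to Step 1.

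\smallskip\noindent\textbf{Step 3: There is no relation.}
Suppose that \eqref{eq:A} vanishes to infinite order, with $s_1<\dots<s_k$. It then vanishes identically, as do its analytic continuations. Choose $\zeta\in\Sigma_*$ with largest real part. Continue in $\sigma$ towards $\zeta-s_1$, along a path that avoids the sets $\Sigma-s_i$ and leads to a singular branch of $T_1$. For $i>1$ we have $\zeta+s_i-s_1\notin\Sigma_*$, so the other terms are holomorphic at the endpoint. Hence $Q_1(\pa_s)T_1$ is holomorphic at $\zeta$. Then so is $T_1$, because it solves a linear differential equation with constant coefficients and holomorphic right side. This is a contradiction.
\end{proof}

Now let $f$ be the homogeneous extension of $F$ to $\RR^4\setminus0$, of degree four. Given a regular level curve, let $A$ be the proportion of the sphere occupied by the disc on its lower side. The reduced space at energy $y$ has symplectic area $2\pi y$. By Stokes' theorem we may take $G(y,s)=yA(s/y^2)$. For two curves on the same level this gives
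\begin{equation}\label{eq:gamma}
d\widetilde G=r\,dG+\gamma\,dy,\qquad r=\widetilde T/T\in\QQ,\qquad\gamma=\widetilde A-rA .
\end{equation}
Both $r$ and $\gamma$ are locally constant in $s$.

\begin{lemma}\label{lem:B}
Condition \textup{(B$'$)} holds if and only if $\gamma$ is irrational whenever a regular level set of $F$ in the closed unit disc has two components. This is so for almost every $F$.
\end{lemma}

\begin{proof}
Apart from finitely many levels, a nonempty level set in the disc is either an ellipse, or one or two arcs of a nondegenerate conic ending on the unit circle. An ellipse lifts to two mirror image tori, and an arc lifts to one symmetric torus. The first assertion now follows from \eqref{eq:gamma}.

Two disjoint arcs of a nondegenerate conic are separated by a line. Choose an affine function $\ell$ that is positive on one and negative on the other, and replace $F$ by $F+t\ell$, keeping the level fixed. The ratio $r$ is continuous and rational, so it does not change. At $t=0$ we have $\pa_tA=-T\bar\ell/(2\pi)$, where $\bar\ell$ is the time average of $\ell$ on the curve. Hence $\pa_t\gamma$ is $\widetilde T/(2\pi)$ times the difference of the two averages, which is nonzero. The pairs $(F,s)$ with $\gamma\in\QQ$ thus form a null set, and Fubini's theorem finishes the proof.
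\end{proof}

\section{Spectral statistics}

\subsection{Proof of Theorem \ref{thm:main}}
If $E$ is uniform in $J$ and $t$ is uniform in $[0,1]$, the laws of $E$ and $E+ht$ differ by $O(h)$ in total variation. We may therefore center the process at $E+ht$. Choose rectangles as in \S\ref{sec:rect}.

By Proposition \ref{prop:poisson} and dominated convergence, the processes of levels converge, jointly with $E$, to independent Poisson processes of intensities $\rho_\nu(E)$. The limit does not depend on the subsequence. By Lemma \ref{lem:match}, passing from levels to eigenvalues moves points by $O(h^7)$. The same lemma shows that a bounded window contains an unmatched eigenvalue with probability $O(\delta)+o(1)$.

Under (B) we have $\sum\rho_\nu\le\rho$ and $\int_J(\rho-\sum\rho_\nu)\le\delta$. Letting $\delta\to0$ gives the result. Under (B$'$), the total intensity of the symmetric rectangles tends in $L^1(J)$ to $(1-\beta)\rho$. That of the others tends to $\beta\rho/2$, and their levels are doubled. \qed

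\subsection{Unfolding and spacings}\label{sec:unfold}
In each application below, $\rho(E)=cE$ and $\beta$ is constant. Moreover the number of eigenvalues below $E$ is $(cE_+^2/2+o(1))h^{-2}$. Choose $h$ so that $n=c/(2h^2)$, and put $x_j=cE_j^2/(2h^2)$. A uniform point of $[0,n]$ is $X=cE^2/(2h^2)$, where $E$ has density $2E$ on $[0,1]$. On bounded windows,
\[
x_j-X=(1+o(1))\,\rho(E)(E_j-E)/h^2 .
\]
Theorem \ref{thm:main} on $J=[\delta,1]$, with $\delta\to0$, shows that the $x_j$ have statistics $\Pi_\beta$.

To deduce \eqref{eq:gaps}, consider the probability that $(X,X+r)$ contains no point. It equals $n^{-1}\sum_{j<n}(x_{j+1}-x_j-r)_++o(1)$, and it tends to $e^{-(1-\beta/2)r}$. The sums are convex in $r$ and the limit is differentiable. So the right derivatives converge, which is \eqref{eq:gaps}.

\subsection{Proof of Theorem \ref{thm:well}}
Put $\ep=\hbar\sqrt{2n}$ and $h=\hbar/\ep$. Then $W=2n\hbar$ satisfies \eqref{eq:W}. Divide the operator by $\ep$ and dilate $x$ by $\ep^{1/2}$. On compact sets the resulting $h$-symbol is
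\[
p_2+\ep^{1/2}V_3+\ep V_4+O(\ep^{3/2}).
\]
The rescaled potential tends locally uniformly to $\frac12|x|^2$, and it is at least $c\min(|x|^2,\ep^{-1})$. The Weyl law with $\rho(E)=E$ follows by the min-max principle.

Let $\mathbf g$ be a self-adjoint quantization of $g$, cut off evenly outside a large ball, with compactly supported kernel. Since $g$ is odd in $\xi$, the unitary operator $\exp(i\ep^{1/2}\mathbf g/h)$ can be taken to commute with complex conjugation. Conjugating by it gives, inside the ball, the symbol
\[
p_2+\ep\big(V_4+\tfrac12H_gV_3\big)+O(\ep^{3/2}+h).
\]
This is (P1). By homogeneity, the period functions at different energies differ only by rescaling, so (A) follows from Proposition \ref{prop:periods}. Theorem \ref{thm:main} and \S\ref{sec:unfold} now give the statistics.

The assertion about connected level sets is contained in Lemma \ref{lem:B}. For the assertion about almost every $V_4$, it suffices by that lemma to show that $V_4\mapsto\langle V_4\rangle$ maps onto the quadratic polynomials in $(S_1,S_3)$ modulo constants. Both spaces have dimension five, so we check injectivity. Suppose that $\langle V_4\rangle$ is constant on $\{p_2=1\}$. On the straight orbit with unit direction $\omega$ it equals $\frac32V_4(\omega)$, so $V_4=c|x|^4$. On a circular orbit it then equals $c$. Thus $\frac32c=c$, and $V_4=0$. \qed

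\medskip
For $V_3=0$ and $V_4=x_1^4+x_1^2x_2^2$, averaging gives
\[
F=\tfrac12+\tfrac34S_3+\tfrac14(S_1^2+S_3^2).
\]
The level curves are circles centered outside the unit disc. So the level sets in the disc are single arcs, (B) is empty, and $\beta=0$.

For the H\'enon--Heiles potential, the threefold symmetry forces $F$ to be radial. Its values on straight and circular orbits are $-\frac5{12}$ and $\frac16$, so $F=\frac16-\frac7{12}(S_1^2+S_3^2)$. The level sets are concentric circles, and $\beta=1$.

\subsection{Proof of Theorem \ref{thm:fixed}}
For $m\leq 1$, all the perturbations are form bounded with respect to $H_0$ with relative bound zero. Hence $\#\{\lambda_j\le\lambda\}\sim\lambda^2/2$. Multiply the operator by $h$ and dilate $x$ by $h^{-1/2}$. This turns $H_0$ into the $h$-quantization of $p_2$.

In case (i), take $W=\log(1/h)$ and $\Omega=\RR^4\setminus0$. The isotropic calculus is pseudolocal, and on compact subsets of $\Omega$ the symbol is $p_2+hW(a_0+o(1))$. So Theorem \ref{thm:main} applies. For $a_0=(x_1^4+x_1^2x_2^2)/p_2^2$, the period functions are rescalings of those in the first example above, so (A) and (B) hold.

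Suppose that \eqref{eq:smallorder} fails along a sequence $m\to0$. For each $m$, choose an offending $n$ so large that, with $h=(2n)^{-1/2}$, we have $W=h^{-m/2}\to\infty$ and the Weyl law holds along the sequence. Then \eqref{eq:W} holds, and the symbol is again $p_2+hW(a_0+o(1))$. This contradicts Theorem \ref{thm:main}.

In case (ii), take $W=\log(1/h)$ and $\Omega=\{S_2\ne0\}$, on which $x\ne0$. In polar coordinates the rescaled vector potential is
\[
\big(\tfrac14W^2+W\log r+O(1)\big)\,d\theta .
\]
Conjugation by the unitary multiplier $\exp(i\lfloor W^2/4\rfloor\theta)$ removes the first term up to $O(1)$. The potential $V$ contributes $O(h)$ to the symbol. So (P1) holds with $q=-S_2r^{-2}\log r$.

An orbit of energy $y$ is an ellipse whose semiaxes satisfy $r_1^2+r_2^2=2y$ and $r_1r_2=|S_2|$. Along it $\dot\theta=S_2/r^2$, and the mean of $\log r$ with respect to $\theta$ is $\log(2r_1r_2/(r_1+r_2))$. Therefore
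\[
f=\frac{\sgn S_2}2\,\log\frac{y+|S_2|}{2S_2^2}.
\]
On the level $f=s$, with $z=e^{-2s\sgn S_2}\in(0,y)$, this gives
\[
|S_2|=\tfrac14\big(z+\sqrt{z^2+8yz}\,\big).
\]
For $y\le1$ the signs of $s$ and $S_2$ agree, so each level set is a single torus and (B) is empty.

The period is a constant multiple of $\pa_s|S_2|$. Thus the $i$th term of \eqref{eq:A} is holomorphic for $|\operatorname{Im}\sigma|<\pi/2$. On the upper edge of this strip, $T_i$ has exactly one singularity, a branch point with
\[
\operatorname{Re}\sigma=-\tfrac12(\sgn S_{2,i})\log(8y/z_i).
\]
These points are distinct for distinct tori. As in Step 3 of Proposition \ref{prop:periods}, $Q_i(\pa_s)$ cannot remove the singularity. Hence (A) holds, and Theorem \ref{thm:main} applies. \qed

\subsection{Proof of Corollary \ref{cor:sphere}}
Take $h=n^{-1/2}$ and $P=h(e^{\ep u}\Delta_{g_0}e^{\ep u})^{1/2}$. Then \eqref{eq:W} holds, and (P1) holds away from the zero section with $p=|\xi|$ and $q=u|\xi|$. The min-max principle gives the Weyl law with $\rho(E)=2E$.

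The odd part of $u$ has average zero on great circles. The form $\langle\mathbf Mx,x\rangle$ has average $\frac12(\operatorname{tr}\mathbf M-\langle\mathbf M\omega,\omega\rangle)$ on the great circle with pole $\omega$. Since $\mathbf M$ is not scalar, it has a simple eigenvalue. Eliminating the corresponding coordinate of $\omega$ puts us in the setting of Proposition \ref{prop:periods}, so (A) holds. Each regular level set consists of two antipodal curves, which time reversal exchanges. So (B$'$) is empty and $\beta=1$. \qed

\end{document}
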